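\documentclass{llncs}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\title{Approximability of the Minimum Tollbooth Problem:\\ One Commodity versus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The minimum tollbooth problem (MINTB) asks for tolls on as few edges as possible that make the socially optimal flow an equilibrium. Basu, Lianeas and Nikolova proved it NP-hard to approximate within $1.1377$ and solved it exactly on series-parallel networks. We show that its approximability on networks with $m$ edges depends sharply on the number of commodities. With one commodity, every constant factor is NP-hard, by a reduction from a recent theorem on directed feedback vertex set. With two commodities, the factor $m^{1-\epsilon}$ is NP-hard for every $\epsilon>0$, and this exponent is optimal. Both results hold for acyclic networks with linear latencies in which every edge is used. On the positive side, we give a randomized polynomial-time $2^{O(\sqrt{\log m})}$-approximation for all single-commodity networks. The algorithm achieves the same ratio for length-bounded cut.
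\end{abstract}

\section{Introduction}

Drivers who choose their own routes settle in an equilibrium whose total travel time is usually larger than necessary \cite{wardrop}. Charging every edge its marginal congestion cost removes this loss \cite{beckmann}, but may require a tollbooth on every road. Many other toll vectors induce the same flow. Hearn and Ramana \cite{hearn} asked for one with the fewest tolled edges, which is the minimum tollbooth problem (MINTB).

\paragraph{Related Work}
Bai, Hearn and Lawphongpanich \cite{bai} proved MINTB NP-hard in multi-commodity networks. Basu, Lianeas and Nikolova \cite{basu} proved that it is NP-hard to approximate within $1.1377$ with one commodity and linear latencies, and this is still the bound reported in 2026 by Klimm and Matuschke \cite{klimm}. The paper \cite{basu} also proves NP-hardness when every edge is used and gives an exact algorithm for series-parallel graphs. It leaves three questions open: whether the case of used edges has an approximation scheme, whether several commodities give stronger hardness, and whether general networks admit approximation algorithms.

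Two deletion problems are closely related. The first is length-bounded cut, which Harks, Sch\"afer and Sieg \cite{harks} reduced to the problem of inducing a prescribed, not necessarily optimal, flow. The best general ratio we know for it is $O(\min\{n^{2/3},\sqrt m\})$, for $n$ vertices and unit lengths, due to Baier et al.\ \cite{baier}. Lee \cite{lee} excluded every constant under the Unique Games Conjecture, a proof of which has now been released \cite{ugc}. The second is directed feedback vertex set. It has an $O(\log n\log\log n)$-approximation \cite{seymour,even}, and a recent preprint \cite{dfvs} proves every constant NP-hard, as was known before under that conjecture \cite{ghmrc}. Both are special cases of deleting arcs to destroy all negative cycles, whose parameterized complexity is studied by B\'erczi et al.\ \cite{berczi}.

\paragraph{Our contribution}
We answer all three questions. Theorem~\ref{thm:one} replaces $1.1377$ by an arbitrary constant, even when every edge is used. The reduction is short and draws its strength from \cite{dfvs}. No other proof in this paper uses that preprint.

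Theorem~\ref{thm:two} determines the exponent for two or more commodities. It is NP-hard to tell whether $m^\epsilon$ tollbooths suffice or $m^{1-\epsilon}$ are needed, whereas the ratio $m$ is trivial.

Theorem~\ref{thm:alg} gives a randomized $2^{O(\sqrt{\log m})}$-approximation for one commodity, with no restriction on the graph or on the size of the numbers. Thus one commodity admits no polynomial hardness factor unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The algorithm works for the general negative-cycle deletion problem, and so also for length-bounded cut. We do not determine the exact single-commodity threshold.

\section{Preliminaries and Problem Definition}

An instance consists of a directed multigraph $G(V,E)$ with $m$ edges, nonnegative nondecreasing latency functions $\ell_e(\cdot)$, and commodities $i$, each with a source $s_i$, a sink $t_i$ and a demand. \emph{Linear} latencies have the form $ax+b$ with $a,b\ge0$. We write $y^+=\max\{y,0\}$ and $\log=\log_2$.

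\smallskip\noindent{\bf Flows.}
A flow distributes each demand over $s_i$--$t_i$ paths. It is \emph{optimal} if it minimizes $\sum_e f_e\ell_e(f_e)$, where $f_e$ is the total flow on $e$. It is a \emph{Nash flow} if each commodity uses only paths of least cost. The input includes an optimal flow $o$ and the rational numbers $\ell_e=\ell_e(o_e)$, called \emph{lengths}. An edge is \emph{used} if $o_e>0$.

\smallskip\noindent{\bf Tolls.}
A vector $\theta\ge0$ is \emph{opt-inducing} if $o$ is a Nash flow for the costs $\ell_e(\cdot)+\theta_e$. Its \emph{size} is the number of edges with $\theta_e>0$. Our hard instances have strictly increasing linear latencies, so their optimal and Nash edge flows are unique.

\begin{definition}[MINTB]
Find an opt-inducing toll vector of least size. This size is denoted by $\OPT$.
\end{definition}

We use two standard facts.

\begin{lemma}\label{lem:pot}
A vector $\theta\ge0$ is opt-inducing if and only if each commodity has a potential $\pi\colon V\to\mathbb R$ with $\pi_v-\pi_u\le\ell_e+\theta_e$ on every edge $e=(u,v)$, and with equality on the edges that this commodity uses.
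\end{lemma}
\begin{proof}
For necessity take tolled distances from the source, with a large constant on unreachable vertices. For sufficiency sum along paths. \qed
\end{proof}

\begin{lemma}\label{lem:real}
Let $o$ be a flow that uses every edge. Let $\ell_e<\bar\ell_e\le2\ell_e$, and suppose that $o$ uses only $\bar\ell$-shortest paths. Then there are strictly increasing linear latencies for which $o$ is optimal and has lengths $\ell_e$.
\end{lemma}
\begin{proof}
Put $\ell_e(x)=(\bar\ell_e-\ell_e)x/o_e+2\ell_e-\bar\ell_e$. The derivative of $x\ell_e(x)$ at $o_e$ is $\bar\ell_e$, so $o$ satisfies the optimality conditions of the convex social cost. \qed
\end{proof}

\section{Hardness Results for MINTB}

\subsection{One commodity with all edges under use}

\begin{theorem}\label{thm:one}
For every constant $\gamma\ge1$, single-commodity MINTB is NP-hard to approximate within $\gamma$. This holds with linear latencies, even if every edge is used and every $s$--$t$ path has three edges.
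\end{theorem}
\begin{proof}
A feedback vertex set of a loopless digraph $D$ is a set of vertices that meets every directed cycle. Approximating its minimum size $k$ within any fixed constant is NP-hard \cite{dfvs}. We may assume $k\ge1$. Let $D$ have $N$ vertices and $N'$ arcs, and put $W=2N+N'$.

For each vertex $v$ of $D$, create nodes $v^-,v^+$, the edges $(s,v^-)$ and $(v^+,t)$, and a bundle of $W$ parallel edges $(v^-,v^+)$. All these edges have length $3$. For each arc $(u,v)$ of $D$, add an edge $(v^-,u^+)$ of length $4$. Let $o$ send one unit along every $s$--$t$ path.

Given a feedback vertex set $C$, number the other vertices by $x_v\in\{1,\dots,N\}$ so that $x_u>x_v$ on every remaining arc $(u,v)$. Put $\pi_s=0$, $\pi_t=N+10$, and
\[
(\pi_{v^-},\pi_{v^+})=(3+x_v,\,6+x_v)\ \text{ if } v\notin C,\qquad
(\pi_{v^-},\pi_{v^+})=(3,\,N+7)\ \text{ if } v\in C.
\]
Along every edge, $\pi$ increases by at least the length. Charging the excess as a toll is opt-inducing by Lemma~\ref{lem:pot}, and leaves the bundles outside $C$ free. Hence $\OPT\le Wk+W\le2Wk$.

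Conversely, take opt-inducing tolls with potential $\pi$. The edges of a bundle carry equal tolls. If the bundle of $u$ is free and $(u,v)$ is an arc, then $\pi_{u^-}+3=\pi_{u^+}\ge\pi_{v^-}+4$. So the vertices with tolled bundles meet every cycle. A $\gamma$-approximation therefore yields a feedback vertex set of size at most $2\gamma k$.

Finally, Lemma~\ref{lem:real} with $\bar\ell_e=5$ supplies the latencies. \qed
\end{proof}

\subsection{Two commodities with all edges under use}

The ratio $m$ is achieved by returning zero tolls if they work, and marginal-cost tolls otherwise. With two commodities little more is possible.

\begin{theorem}\label{thm:two}
For every $\epsilon\in(0,1/2)$, it is NP-hard to distinguish two-commodity instances with $\OPT\le m^\epsilon$ from those with $\OPT\ge m^{1-\epsilon}$. This holds for acyclic networks with linear latencies in which every edge is used.
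\end{theorem}

We first create a gap for sparse nonnegative solutions of linear equations, and then express the equations by tolls. Expanding graphs were used to obtain polynomial hardness factors by Umans \cite{umans}, and hash families were used to create gaps in monotone problems by Marx \cite{marx}. Amplifying a gap by self-composition is standard \cite{abss}. Itai \cite{itai} used two commodities to encode linear equations in flows.

\begin{lemma}\label{lem:sparse}
For every $\eta\in(0,1)$ there is a polynomial-time map from 3-CNF formulas to $0/1$ matrices $A$ with the following properties. The matrix has $\tau$ marked columns, where $\tau$ exceeds any prescribed constant. It has at most $\tau^7$ entries and no zero row or column. Moreover:\\
(I) If the formula is satisfiable, $Ax=\mathbf1$ has a $0/1$ solution with at most $\tau^\eta$ nonzero marked coordinates.\\
(II) Otherwise, every real solution $x\ge0$ has at least $\tau^{1-\eta}$ nonzero marked coordinates.
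\end{lemma}
\begin{proof}
Take one coordinate for each variable and each pair of clauses containing it. Represent a satisfying assignment of clause $i$ by the binary vector that has the assigned values in the coordinates involving $i$ and zeros elsewhere. Let $S_i$ be the set of these at most seven vectors. After padding with zero coordinates and sets $\{0\}$, we have $S_1,\dots,S_N\subseteq\F_2^N$, with $N$ a large power of two. The formula is satisfiable if and only if $0\in S_1+\dots+S_N$.

\paragraph{Hash functions.}
Fix a large constant $d$, and put $h=N^d$, $q=N^{d+8}$, $K=h^d$ and $\Sigma=\F_q^d$. View vectors as polynomials of degree less than $N$ over $\F_q$. Let $\Pi$ be an irreducible polynomial of degree $N$, which can be found deterministically \cite{shoup}. For $r\in\F_q$ define
\[
H_r(f)=\bigl((f^{h^j}\bmod\Pi)(r)\bigr)_{j=0}^{d-1}\in\Sigma.
\]
These maps are additive because $h$ is a power of two. Guruswami, Umans and Vadhan \cite{guv} prove that $\sum_r|H_r(U)|\ge(q-(N-1)(h-1)d)|U|$ for every set $U$ of at most $h^d$ such polynomials. With $\zeta=N^{-6}$ and $N\ge d$, this gives
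\begin{equation}\label{eq:guv}
\textstyle\sum_r|H_r(U)|\ge(1-\zeta)q|U|\qquad\text{whenever }|U|\le K.
\end{equation}

\paragraph{The equations.}
Take a complete binary tree with leaves $1,\dots,N$. For a node $I$, let $S_I$ be the sumset of the $S_i$ below it. The unknowns are the point probabilities of the following distributions, for all nodes $I$ and all $r,r'\in\F_q$.
\begin{enumerate}
\item A distribution $P_I^r$ on $\Sigma$, whose unknowns are the marked ones. At the root it must be concentrated on $0$.
\item A distribution $P_I^{r,r'}$ on $\Sigma^2$ with marginals $P_I^r$ and $P_I^{r'}$.
\item At a leaf $i$, one distribution on $S_i$, whose image under $(H_r,H_{r'})$ must be $P_i^{r,r'}$ for all $r,r'$.
\item At a node $I$ with children $I_1,I_2$, a distribution $Q_I^r$ on $\Sigma^2$ and a distribution $Q_I^{r,r'}$ of $(a_1,a_2,a_1',a_2')\in\Sigma^4$. Under the latter we require
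\[
(a_1,a_2)\sim Q_I^r,\quad(a_1',a_2')\sim Q_I^{r'},\quad(a_j,a_j')\sim P_{I_j}^{r,r'}\ (j=1,2),\quad(a_1+a_2,a_1'+a_2')\sim P_I^{r,r'}.
\]
\end{enumerate}
Each requirement says either that some probabilities sum to $1$, or that an event under one distribution is as likely as a point under another. Replacing the point by its complement turns the second kind into the first. We obtain a $0/1$ system $Ax=\mathbf1$ with no zero row or column. It has $O(Nq^{2d+2})$ rows and $O(Nq^{4d+2})$ columns, of which $\tau=(2N-1)q^{d+1}$ are marked. So it has at most $\tau^7$ entries, and $N^{d^2}\le\tau\le N^{d^2+9d+10}$.

If the formula is satisfiable, choose vectors with sum $0$ and take point masses at the hashes of their partial sums. Only $(2N-1)q\le N^{d+10}$ marked unknowns are nonzero, which gives (I) for large $d$.

\paragraph{Decoding.}
Suppose that a solution has at most $K/4$ nonzero marked unknowns. We show that the formula is satisfiable. Since $K=N^{d^2}$, this gives (II) for large $d$.

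Let $r,r'$ be independent and uniform. We claim that each node $I$ of height $j$ has a distribution $\mu_I$ on $S_I$ whose image under $(H_r,H_{r'})$ has expected total variation distance at most $\delta_j=32^j\zeta$ from $P_I^{r,r'}$. At the leaves this is requirement 3.

Suppose that the claim holds at a node $I$, with error $\delta$. Let $U$ be the set of $f\in S_I$ such that $H_r(f)$ lies in the support of $P_I^r$ for at least half of all $r$. Then $\mu_I(U)\ge1-2\delta$. Also $|U|<K$, since a subset $U'$ of size $K$ would have $\sum_r|H_r(U')|\le K/4+qK/2$, contrary to \eqref{eq:guv}.

Order $U$ by decreasing probability. Let $D_I^r(a)$ be the first $f\in U$ with $H_r(f)=a$, or any element of $S_I$ if there is none. For an initial segment $U'$, exactly $\sum_r|H_r(U')|$ pairs $(f,r)\in U'\times\F_q$ satisfy $D_I^r(H_r(f))=f$. The restriction of $\mu_I$ to $U$ is a nonnegative combination of indicators of initial segments. So by \eqref{eq:guv}, a vector $f\sim\mu_I$ is decoded wrongly from $H_r(f)$ with probability at most $2\delta+\zeta$. Consequently, for $(a,a')\sim P_I^{r,r'}$, except with probability $\delta+2(2\delta+\zeta)$,
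\begin{equation}\label{eq:dec}
D_I^r(a)=D_I^{r'}(a'),\quad\text{and $(H_r,H_{r'})$ maps this vector to }(a,a').
\end{equation}

Now let $I$ have children $I_1,I_2$ of height $j$. Sample from $Q_I^{r,r'}$ and put
\[
g=D_{I_1}^r(a_1)+D_{I_2}^r(a_2),\qquad g'=D_{I_1}^{r'}(a_1')+D_{I_2}^{r'}(a_2').
\]
Given $r,r'$, the law $\mu^r$ of $g$ depends only on $r$, and the law of $g'$ is $\mu^{r'}$. Apply \eqref{eq:dec} to both children. Except with probability $\xi=10\delta_j+4\zeta$, we have $g=g'$ and $(H_r(g),H_{r'}(g))=(a_1+a_2,a_1'+a_2')$. The first equality gives an $r_0$ such that the expected distance between $\mu^r$ and $\mu^{r_0}$ is at most $\xi$. By the second, $\mu_I=\mu^{r_0}$ satisfies the claim with error $2\xi\le\delta_{j+1}$.

At the root the error is $N^5\zeta=1/N$. Hence some $f\in S_1+\dots+S_N$ has $H_r(f)=0$ for at least half of all $r$. Applying \eqref{eq:guv} to $\{0,f\}$ shows that $f=0$. \qed
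\end{proof}

\begin{proof}[of Theorem~\ref{thm:two}]
Apply Lemma~\ref{lem:sparse} with $\eta=\epsilon/2$. Put $W=\lceil\tau^{1-\eta}\rceil\le\tau$ and $\kappa=\lceil20/\epsilon\rceil$. We build gadgets, each with an entry and an exit. A gadget of height $0$ is a single edge. In a gadget of height $j\ge1$, a \emph{bundle} means $W^j$ parallel edges, and the construction is as follows.
\begin{enumerate}
\item For each row of $A$, join the entry to the exit by a chain. The chain has one \emph{shared edge} for each $1$ in the row, labelled by its column, with a bundle before, between and after these edges.
\item For each marked column $c$, pick a row containing $c$ and add a second chain for that row. In it, replace the shared edge of $c$ by a new gadget of height $j-1$, called \emph{child} $c$.
\item Add a \emph{hub} node, and for each column $c$ an edge from the hub to a new node $y_c$. For each shared edge $(u,v)$ labelled $c$ in these chains, add a bundle from $y_c$ to $u$ and a bundle from $v$ to the global sink $t_2$. If $j\ge2$, add an edge from the hub to the hub of each child.
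\end{enumerate}
The network is a gadget of height $\kappa$, with entry $s_1$, exit $t_1$ and hub $s_2$, together with a \emph{direct edge} $(s_1,t_1)$. Apart from its children, each gadget has at most $\tau^9$ single edges and bundles. There are $\tau^{\kappa-j}$ gadgets of height $j$, so $\tau^\kappa\le m\le\tau^{\kappa+10}$.

The network is acyclic. Let $\phi$ number its nodes in topological order. Give each edge $(u,v)$ the length $\phi_v-\phi_u$, and add $1$ to the length of the direct edge. Let commodity 1 use every edge that lies on an $s_1$--$t_1$ path. Let commodity 2 use all paths that descend through hubs to some $y_c$, cross one shared edge, and go straight to $t_2$. Then every edge is used. Paths with the same ends have equal length, except for the direct edge, so it suffices to compare their tolls.

\paragraph{Satisfiable case.}
Take $x$ from (I). Call the top gadget \emph{active}, and call child $c$ of an active gadget active if $x_c=1$. An active gadget of height $0$ gets toll $1$. In any other active gadget, put toll $x_c$ on the shared edges labelled $c$, and toll $1-x_c$ on the edges from the hub to $y_c$ and to the hub of child $c$. All other tolls are zero.

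Since $Ax=\mathbf1$, induction shows that each entry--exit path pays $1$ in an active gadget and $0$ in an inactive one. So all $s_1$--$t_1$ paths cost the same as the direct edge. Each path from $s_2$ pays exactly $1$ up to and including its first shared edge, and the paths used by commodity 2 pay nothing more. The tolls are therefore opt-inducing. There are at most $(\kappa+1)\tau^{\eta\kappa}$ active gadgets, so $\OPT\le\tau^{\eta\kappa+10}\le m^\epsilon$.

\paragraph{Unsatisfiable case.}
Take any opt-inducing tolls. By Lemma~\ref{lem:pot}, the edges of a bundle carry equal tolls, and all entry--exit paths of a gadget pay the same amount, which we call its \emph{value}. The direct edge forces the top gadget to have value at least $1$. We claim that a gadget of height $j$ and value $\Delta>0$ contains at least $W^j$ tolled edges.

This is clear if $j=0$ or if one of the gadget's own bundles is tolled. Otherwise, the used paths of commodity 2 through $y_c$ force all its shared edges labelled $c$ to carry the same toll, say $\Delta x_c$. The chains of step 1 give $Ax=\mathbf1$. The chains of step 2 show that child $c$ has value $\Delta x_c$. By (II), at least $W$ children have positive value. They are edge-disjoint, so the claim follows by induction. Thus $\OPT\ge\tau^{(1-\eta)\kappa}\ge m^{1-\epsilon}$.

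It remains to choose the latencies. Lemma~\ref{lem:real} applies with $\bar\ell_{(u,v)}=2(\phi_v-\phi_u)$ on every edge, since $\phi_{t_1}-\phi_{s_1}>1$. \qed
\end{proof}

\section{Algorithm for MINTB on Single-Commodity Networks}

In \emph{negative-cycle deletion} we are given a digraph $D=(V,A)$ with rational arc lengths $c_e$. A set $C\subseteq A$ is \emph{feasible} if $D-C$ has no negative cycle, and we seek a smallest feasible set. From a single-commodity instance we form $D$ by keeping each edge $e=(u,v)$ with length $\ell_e$ and adding, if $e$ is used, $m+1$ reverse arcs $(v,u)$ of length $-\ell_e$.

\begin{lemma}\label{lem:equiv}
The set $E$ is feasible, and so is the support of any opt-inducing toll vector. From a feasible set $C$ with $|C|\le m$ one can compute opt-inducing tolls supported in $C$.
\end{lemma}
\begin{proof}
A negative cycle of reverse arcs would give a used cycle of positive length, and cancelling flow on it would improve $o$. So $E$ is feasible. The second claim follows from Lemma~\ref{lem:pot}. For the third, compute $\pi$ with $\pi_v-\pi_u\le c_e$ on all arcs $e=(u,v)$ of $D-C$. Each used edge keeps a reverse arc, so it has $\pi_v-\pi_u\ge\ell_e$. Take $\theta_e=(\pi_v-\pi_u-\ell_e)^+$. \qed
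\end{proof}

From now on $D$ is an arbitrary instance of negative-cycle deletion, without loops, and $n\ge|V|,|A|$ is sufficiently large. By the theorem of Frank and Tardos \cite{franktardos}, we can in polynomial time replace the lengths by integers of $O(n^3)$ bits without changing the sign of any sum of distinct lengths. We assume that this has been done.

\subsubsection{Algorithm structure:}
A \emph{local distribution} of range $M$ assigns to each set of at most three vertices a joint distribution of values $X_v\in\{0,\dots,M\}$, with consistent marginals. This is a Sherali--Adams relaxation \cite{sa} of a random potential. For $M\le n^6$ it is described by a linear program of polynomial size.

The algorithm has three procedures. \textsc{Sharpen} takes a function that increases a little along many arcs and replaces it by a nearby random function that increases along few arcs. \textsc{Sample} uses it to turn a local distribution into a true random potential. \textsc{Scale} applies \textsc{Sample} at each scale of the input numbers. The ellipsoid method supplies fractional arc weights that guide all scales at once.

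\paragraph{Distances.}
Fix a local distribution with $1\le M\le n^6$, and put $K=2^{\lceil\sqrt{\log n}\rceil}$. Let $P=V\times\{-3M,\dots,3M\}$, where the point $(v,a)$ stands for $X_v+a$. For $p=(u,a)$ and $q=(v,b)$, let $Z_{pq}=(X_v+b)-(X_u+a)$. For $\lambda\ge1$ and $J>0$ define
\[
d_{\lambda,J}(p,q)=\min_{\sigma\in\mathbb Z_{\ge0}}\Bigl\{K^4\sigma+\lambda\,\E\min\{J,(Z_{pq}-\sigma)^+\}\Bigr\}.
\]
Call $F\colon P\to\mathbb R$ \emph{$(\lambda,J)$-Lipschitz} if $F(q)-F(p)\le d_{\lambda,J}(p,q)$ for all $p,q$.

\paragraph{Procedure {\upshape\textsc{Sharpen}}$(\lambda,J)$.}
The input is a family of at most $|P|$ functions $F$, each $(\lambda,J)$-Lipschitz. For each of them the procedure returns a function $\widetilde F$.
\begin{enumerate}
\item If $\lambda\ge n$, return $F$. Otherwise, if $J\le1$, return $J\lfloor F/J+\vartheta\rfloor$ with $\vartheta$ uniform in $[0,1)$.
\item Let $g_p=d_{\lambda,J/K}(p,\cdot)$ and $h_p=d_{K\lambda,J}(p,\cdot)$ for $p\in P$. Obtain all $\tilde g_p$ by one call of \textsc{Sharpen}$(\lambda,J/K)$, and all $\tilde h_p$ by one call of \textsc{Sharpen}$(K\lambda,J)$.
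\item Draw $\vartheta$ uniformly from $[0,KJ)$ and define the staircase
$\psi(y)=\int_0^y\mathbf1[(w+\vartheta)\bmod KJ<2J]\,dw$.
\item Draw independent exponential variables $s_p$ of mean $J$. If some $s_p$ exceeds $KJ/2$, return $F$. Otherwise return
\[
\widetilde F(q)=\min_{p\in P}\{b_p(q)-s_p\},\qquad
b_p(q)=F(p)+\tilde g_p(q)+\psi(\tilde h_p(q))+2\bigl(\tilde h_p(q)-K^3J/4\bigr)^+.
\]
\end{enumerate}
Choosing a centre by exponential shifts follows Miller, Peng and Xu \cite{mpx}. Continuous variables are used for readability. All data lie on a grid with polynomially many bits, and the proofs apply to uniform and geometric variables on that grid.

\paragraph{Procedure {\upshape\textsc{Sample}}.}
Apply \textsc{Sharpen}$(K^2,7M)$ to $F(v,a)=K^2(\E X_v+a)$. Draw $T$ uniformly from $(0,K^2M]$, and return $x_v=-\min\{a:\widetilde F(v,a)\ge T\}$ for each $v$.

\paragraph{Procedure {\upshape\textsc{Scale}}$(z)$.}
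The input is a vector of weights $z\in[1/n,2]^A$. Call a linear inequality \emph{valid} if it holds for every vector that dominates the indicator of a feasible set. Let $\beta$ be the factor in Lemma~\ref{lem:sample} below, and put
\[
\delta=\frac1{100\beta},\qquad R=13n^2,\qquad M=nR^2,\qquad\Delta_i=R^{-i}\max\{1,\max_e|c_e|\}.
\]
The procedure maintains a partition of $V$ into \emph{clusters}, initially $\{V\}$, and a set of \emph{live} arcs inside clusters, initially $A$. An arc stops being live when it is \emph{deleted}, which puts it in the output, or \emph{discarded}, which does not. First delete all arcs with $z_e>\delta$. Then run phases $i=0,1,\dots$ while $\Delta_i\ge1/n$. At the start of phase $i$, all live arcs have $c_e\ge-\Delta_i$. The phase treats each cluster $S$ as follows.
\begin{enumerate}
\item Put $\hat c_e=\lceil c_e/\Delta_{i+2}\rceil$. Find a local distribution of range $M$ with $\Pr[X_v-X_u>\hat c_e]\le z_e$ for each live arc $e=(u,v)$ in $S$. If there is none, stop and return the inequality in $z$ given by Farkas' lemma.
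\item Draw $x^1,\dots,x^L$ independently by \textsc{Sample}, where $L$ is odd and of order $\log n$, with a large constant. For each $w\in S$, put $y^w_v=\Delta_{i+2}\cdot\operatorname{median}_j(x^j_v-x^j_w)$. Call a live arc $e=(u,v)$ in $S$ \emph{bad for $w$} if $c_e+y^w_u-y^w_v<-\Delta_{i+1}$. Choose $w$ with the fewest bad arcs and delete them. On the other live arcs in $S$, replace $c_e$ by $c_e+y^w_u-y^w_v$.
\item Discard the arcs in $S$ with $c_e>n\Delta_{i+1}$.
\item While a cluster inside $S$ contains $u,v$ whose $z$-distance along live arcs exceeds $\delta$, split it as follows. The out-ball of $u$ and the in-ball of $v$ of radius $\delta/2$ are disjoint, so one of them contains at most half of the cluster. Suppose it is the out-ball, the other case being symmetric. Choose an out-ball $U$ of $u$, of radius at most $\delta/2$, such that the number of live arcs leaving $U$ is at most $(4/\delta)\ln(3n^2)$ times the weight of the live arcs with tail in $U$. Delete the arcs leaving $U$, discard those entering it, and make $U$ a separate cluster.
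\end{enumerate}
Scaling with potentials is classical \cite{goldberg}. Step 4 is region growing \cite{gvy}, charged to the smaller side as in \cite{bgw}.

\subsection{Approximation ratio and time complexity}

\subsubsection{Proof outline:}
Lemma~\ref{lem:dist} bounds a distance by two others. The first is truncated at a $K$ times smaller scale. The second is $K$ times more sensitive, but has coefficient $1/K$. The staircase realizes this coefficient by being flat on all but a $2/K$ fraction of the line, which cancels the extra sensitivity. So each of the $O(\sqrt{\log n})$ levels of recursion loses only a constant factor (Lemma~\ref{lem:sharpen}), and powers of $K$ are lost only once (Lemma~\ref{lem:sample}). Lemma~\ref{lem:scale} shows that each arc pays in only $O(\log n)$ of the phases.

\subsubsection{Proof of correctness:}

\begin{lemma}\label{lem:dist}
The function $d_{\lambda,J}$ vanishes on the diagonal, satisfies the triangle inequality, and is at most $\lambda J\Pr[Z_{pq}>0]$. Every $(\lambda,J)$-Lipschitz $F$ satisfies $0\le F(v,a+1)-F(v,a)\le K^4$. In the notation of \textsc{Sharpen}, we always have $d_{\lambda,J}(p,q)\le h_p(q)$, and
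\[
d_{\lambda,J}(p,q)\le g_p(q)+h_p(q)/K\qquad\text{if }h_p(q)\le K^3J.
\]
\end{lemma}
\begin{proof}
Under the joint distribution of three vertices, $Z_{pr}=Z_{pq}+Z_{qr}$. The map $y\mapsto\min\{J,y^+\}$ is nondecreasing and subadditive, so adding the two shifts gives the triangle inequality. The other elementary bounds follow by taking $\sigma=0$ or $\sigma=1$, and by monotonicity in $\lambda$.

If $h_p(q)\le K^3J$, the shift attaining $h_p(q)$ is at most $J/K$. Hence $\lambda\E\min\{J,(Z_{pq}-J/K)^+\}\le h_p(q)/K$. For every $\sigma\ge0$ and every real $Z$,
\[
\min\{J,(Z-\sigma)^+\}\le\min\{J/K,(Z-\sigma)^+\}+\min\{J,(Z-J/K)^+\}.
\]
Apply this with the shift attaining $g_p(q)$ and take expectations. \qed
\end{proof}

By the triangle inequality, both recursive calls receive Lipschitz functions. Define the \emph{depth} of $(\lambda,J)$ as $i+j$, where $i,j$ are the least nonnegative integers with $J\le K^i$ and $\lambda K^j\ge n$. Put $\chi_J(y)=1+y/J$ for $y>0$, and $\chi_J(y)=0$ for $y\le0$. This function is nondecreasing and subadditive.

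\begin{lemma}\label{lem:sharpen}
If $(\lambda,J)$ has depth $k$, then each output of \textsc{Sharpen}$(\lambda,J)$ has the following properties.\\
(a) Always $|\widetilde F-F|\le KJ$.\\
(b) Always $0\le\widetilde F(v,a+1)-\widetilde F(v,a)\le2K^4\cdot4^k$.\\
(c) For all $q,q'\in P$, with $\rho=\Pr[Z_{qq'}>0]+1/n$ and $B_k=4K^2e^{12k}$,
\[
\E\,\chi_J\bigl(\widetilde F(q')-\widetilde F(q)\bigr)\le B_k\lambda\rho.
\]
\end{lemma}
\begin{proof}
If $K\lambda\rho\ge1$, then (a) implies (c), because the value of $\chi_J$ is at most $1+2K+\lambda\rho\le4K^2\lambda\rho$. This settles the case $\lambda\ge n$. In the other base case, $J\le1$, properties (a) and (b) are immediate. There $(\widetilde F(q')-\widetilde F(q))^+/J$ is an integer of mean $(F(q')-F(q))^+/J\le\lambda\rho$, which gives (c).

Otherwise both recursive calls have depth $k-1$, and we use induction. Call it a \emph{failure} if some $s_p$ exceeds $KJ/2$. This has probability at most $|P|e^{-K/2}\le1/n$, and on failure (a) and (b) hold. Without failure, (b) holds because $\psi$ has slope between $0$ and $1$, so that each $b_p$ has increments between $0$ and $(1+1+2)\cdot2K^4\cdot4^{k-1}$.

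\paragraph{Property (a).}
Put $b^\circ_p(q)=F(p)+g_p(q)+2h_p(q)/K$. We have $|\tilde g_p-g_p|\le J$, $|\tilde h_p-h_p|\le KJ$ and $|\psi(y)-2y/K|\le2J$. So the sum of the first three terms of $b_p(q)$ is within $5J$ of $b_p^\circ(q)$. It follows that
\begin{equation}\label{eq:lower}
b_p(q)\ge F(q)+h_p(q)/K-5J.
\end{equation}
Indeed, for $h_p(q)\le K^3J$ this is the last bound of Lemma~\ref{lem:dist}. For $h_p(q)>K^3J$, the fourth term of $b_p(q)$ is at least $h_p(q)\ge F(q)-F(p)$. On the other hand, $b_q(q)\le F(q)+5J$. Without failure, these bounds give (a). They also show that any $p$ attaining the minimum at $q$ has $h_p(q)/K\le10J+KJ/2$. Such a $p$ therefore lies in the deterministic set
\[
\mathcal N=\{p:h_p(q)\le K^2J\}.
\]

\paragraph{Property (c).}
We may assume $K\lambda\rho<1$. For $p\in\mathcal N$ we then have $h_p(q')\le h_p(q)+K\lambda J\rho\le K^2J+J$. So the fourth term of $b_p$ vanishes at both $q$ and $q'$.

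Fix $p\in\mathcal N$, condition on the recursive calls, and put $y=\tilde h_p(q')-\tilde h_p(q)$. If $y\le0$, the staircase term does not increase from $q$ to $q'$. If $y>0$, it increases with probability at most $(y+2J)/(KJ)$, and its expected increase is $2y/K$. The expected $\chi_J$-value of its increase is thus at most $3\chi_J(y)/K$. Since $\chi_J\le\chi_{J/K}$, induction gives
\begin{equation}\label{eq:fixed}
\E\,\chi_J\bigl(b_p(q')-b_p(q)\bigr)\le B_{k-1}\lambda\rho+\frac3K\,B_{k-1}K\lambda\rho=4B_{k-1}\lambda\rho.
\end{equation}

Let $p^*$ minimize $b_p(q)-s_p$ over $\mathcal N$. Let $\nu_p$ be the probability that $p$ is the unique minimizer of $b_p^\circ(q)-s_p$ over $\mathcal N$, so that $\sum_p\nu_p\le1$. Condition on everything except $s_p$. The event $p^*=p$ requires $s_p$ to reach a certain threshold. Since $|b_{p'}(q)-b^\circ_{p'}(q)|\le5J$ for all $p'\in\mathcal N$, exceeding this threshold by more than $10J$ makes $p$ the unique minimizer for $b^\circ$. The exponential tail now gives
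\[
\Pr[p^*=p\mid\tilde g,\tilde h,\vartheta]\le e^{10}\nu_p.
\]
Without failure, $\widetilde F(q')-\widetilde F(q)\le b_{p^*}(q')-b_{p^*}(q)$. On failure, the value of $\chi_J$ is at most $1+\lambda\rho\le2$. By \eqref{eq:fixed}, the expectation in (c) is at most $4e^{10}B_{k-1}\lambda\rho+2/n\le B_k\lambda\rho$. \qed
\end{proof}

\begin{lemma}\label{lem:sample}
\textsc{Sample} runs in polynomial time. There is $\beta=2^{O(\sqrt{\log n})}$ such that, for all $u,v$ and all integers $c$,
\[
\Pr[x_v-x_u>c]\le\beta\bigl(\Pr[X_v-X_u>c]+1/n\bigr).
\]
\end{lemma}
\begin{proof}
The function $F$ is $(K^2,7M)$-Lipschitz, because $Z_{pq}\le7M$ and $Z_{pq}\le\sigma+(Z_{pq}-\sigma)^+$. The depth is $k=O(\sqrt{\log n})$. There are at most $2^{k+1}$ calls of \textsc{Sharpen}, each doing polynomial work.

By (a), $a-M\le\widetilde F(v,a)/K^2\le a+2M$. Hence $-x_v$ exists and lies in $(-2M,2M]$. The claim is trivial for $c<-M$, so let $c\ge-M$ and suppose that $x_v-x_u>c$. Put $a=-x_u-1\in[-2M,2M)$. Then $-x_v\le a-c<3M$, and by monotonicity
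\[
\widetilde F(u,a)<T\le\widetilde F(v,a-c),\qquad T\le\widetilde F(u,a+1).
\]
For fixed $a$, property (c) bounds the probability of $\widetilde F(v,a-c)>\widetilde F(u,a)$ by $B_kK^2(\Pr[X_v-X_u>c]+1/n)$. Given $\widetilde F$, property (b) bounds the probability of $\widetilde F(u,a)<T\le\widetilde F(u,a+1)$ by $2K^2\cdot4^k/M$. Summing over at most $4M$ values of $a$ gives the claim with $\beta=8K^4\cdot4^kB_k$. \qed
\end{proof}

\begin{lemma}\label{lem:scale}
\textsc{Scale}$(z)$ runs in polynomial time and returns either a feasible set or a valid inequality violated by $z$. The expected number of arcs that it deletes before stopping is $O(\beta\log^2n)\sum_ez_e$.
\end{lemma}
\begin{proof}
There are $O(n^3)$ phases. Step 2 preserves the lengths of closed walks and restores the invariant $c_e\ge-\Delta_{i+1}$. An arc is discarded only when it lies on no negative cycle of live arcs. After the last phase, each cycle of live arcs has integer length greater than $-1$. So the deleted arcs then form a feasible set.

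In step 1 we have $\hat c_e\ge-R^2$. If $C$ is feasible, the live arcs outside $C$ contain no negative $\hat c$-cycle, and shortest-path distances give an integer potential for them with values in $[0,M]$. The linear program is thus solvable whenever $z$ dominates the indicator of $C$, so the returned inequality is valid.

\paragraph{Deletions outside step 2.}
At most $\sum_ez_e/\delta$ arcs are deleted at the start. For step 4, consider
\[
\Phi(r)=1/n+\sum_{\text{live }e=(a,b)}\min\{z_e,(r-\operatorname{dist}_z(u,a))^+\}.
\]
Except at finitely many $r$, the derivative $\Phi'(r)$ is at least the number of arcs leaving the ball of radius $r$. Since $\Phi(\delta/2)\le3n^2\Phi(0)$, some such $r\le\delta/2$ has $\Phi'(r)\le(2/\delta)\ln(3n^2)\Phi(r)$. If any arc leaves this ball, then $\Phi(r)$ is at most twice the weight of the arcs with tail in it. So $U$ exists. Each time the weight of an arc is counted, the cluster of one of its ends is at least halved. Step 4 thus deletes $O(\delta^{-1}\log^2n)\sum_ez_e$ arcs in total.

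\paragraph{Deletions in step 2.}
Fix a cluster $S$ in phase $i$ and condition on the past. Call two of its vertices \emph{close} if they lie on a common closed walk of live arcs, possibly trivial, of weight at most $2\delta$ and $\hat c$-length at most $3n^2$. Any two vertices of $S$ that share a cluster at the end of phase $i+1$ are close. Indeed, steps 3 and 4 of that phase leave a closed walk through them with at most $2n$ arcs, weight at most $2\delta$, and length at most $2n^2\Delta_{i+2}$.

If some $w$ is close to more than half of $S$, fix it, and let $Y$ consist of all vertices that are close to a vertex close to $w$. Otherwise let $Y=\emptyset$ and fix any $w\in S$. In both cases, a cluster that contains more than half of $S$ at the end of phase $i+1$ lies within $Y$. So the cluster of a vertex outside $Y$ is halved within two phases. Each vertex is therefore outside its set $Y$ in only $O(\log n)$ phases.

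It suffices to count the arcs that are bad for this $w$. Say that a sample \emph{violates} $e=(u,v)$ if $x_v-x_u>\hat c_e$. By Lemma~\ref{lem:sample} this has probability at most $2\beta z_e$. If no sample violates $e$, then $y^w_v-y^w_u\le\Delta_{i+2}\hat c_e\le c_e+\Delta_{i+2}$, and $e$ is not bad. So every arc is bad with probability at most $2\beta Lz_e$.

We now show that, with probability at least $1-n^{-10}$, no arc inside $Y$ is bad. Each $v\in Y$ has a walk from $w$ and a walk back to $w$, of total weight at most $4\delta$, whose $\hat c$-lengths $p_v$ and $q_v$ satisfy $p_v+q_v\le6n^2$. With probability at least $1-8\beta\delta>0.9$ a sample violates no arc of these walks, and then $-q_v\le x_v-x_w\le p_v$. By the Chernoff bound, the medians satisfy these inequalities for all $v\in Y$ with probability at least $1-n^{-10}$. Assume that they do, and let $e=(u,v)$ be a live arc inside $Y$. Since $18\beta\delta<1$, some possible sample violates neither $e$ nor the walks of $u$ and $v$. This shows that $-q_v-p_u\le\hat c_e$. Hence
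\[
y^w_v-y^w_u\le\Delta_{i+2}(p_v+q_u)\le\Delta_{i+2}(12n^2+\hat c_e)\le c_e+\Delta_{i+1},
\]
and $e$ is not bad.

The expected number of deletions in this step is thus at most $n^{-9}$ plus $2\beta L$ times the weight of the live arcs in $S$ with an end outside $Y$. Each arc is counted in $O(\log n)$ phases. Summing over the $O(n^4)$ pairs of a phase and a cluster completes the proof. \qed
\end{proof}

\begin{theorem}\label{thm:alg}
Negative-cycle deletion on digraphs with at most $n$ vertices and arcs has a randomized polynomial-time algorithm that achieves ratio $2^{O(\sqrt{\log n})}$ with high probability. Consequently, single-commodity MINTB has such an algorithm with ratio $2^{O(\sqrt{\log m})}$.
\end{theorem}
\begin{proof}
We use the round-or-cut method \cite{carr}. If there is no negative cycle, return $\emptyset$. Otherwise try each $k\in\{1,\dots,n\}$ as the optimum. Run the central-cut ellipsoid method \cite{gls} on
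\[
\mathcal Q_k=\Bigl\{z\in[1/n,2]^A:\ \textstyle\sum_ez_e\le k+2\Bigr\}.
\]
At a centre outside $\mathcal Q_k$, cut with a violated constraint. At a centre $z\in\mathcal Q_k$, run \textsc{Scale}$(z)$ independently $n$ times. By Lemma~\ref{lem:scale} and Markov's inequality, except with probability $2^{-n}$, some run returns either a feasible set of size $O(\beta\log^2n)(k+2)$ or a violated valid inequality. Stop in the first case, and cut in the second.

Let $C^*$ be optimal and $k=|C^*|$. The cube $\mathbf1_{C^*}+[1/n,2/n]^A$ lies in $\mathcal Q_k$, satisfies every valid inequality, and has volume at least $n^{-n}$. So only polynomially many cuts are possible, and with high probability the method finds a set of size $O(\beta\log^2n)|C^*|$. We impose this iteration bound for every $k$ and return the smallest feasible set found, or $A$ if none is found.

For MINTB we have $n=O(m^2)$. Take the smaller of the returned set and $E$, and apply Lemma~\ref{lem:equiv}. \qed
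\end{proof}

\begin{corollary}
In a directed or undirected graph with $m$ edges of nonnegative length, deleting the fewest edges so that the $s$--$t$ distance becomes at least a given $\Lambda$ has a randomized polynomial-time $2^{O(\sqrt{\log m})}$-approximation.
\end{corollary}
\begin{proof}
In the directed case add $m+1$ arcs $(t,s)$ of length $-\Lambda$. Negative cycles then correspond to $s$--$t$ paths shorter than $\Lambda$. In the undirected case, first replace each edge by two opposite arcs, which loses a factor of at most two. \qed
\end{proof}

\section{Conclusion}

With two or more commodities, MINTB has no $m^{1-\epsilon}$-approximation unless $\mathrm P=\mathrm{NP}$. With one commodity, every constant factor is NP-hard, but the ratio $2^{O(\sqrt{\log m})}$ is achievable. We were not able to decide whether one commodity admits a polylogarithmic ratio. In our algorithm the obstacle is that both recursive calls of \textsc{Sharpen} are charged for the same arc. By the reduction of Theorem~\ref{thm:one}, a ratio of $o(\log m\log\log m)$ would improve the bound of \cite{seymour,even} for directed feedback vertex set.

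\end{document}
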